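\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cR}{\mathcal R}
\newcommand{\g}{\mathfrak g}
\newcommand{\R}{\mathbb R}
\newcommand{\wk}{L^1\to L^{1,\infty}}

\begin{document}

\title[Weak $(1,1)$ estimates at the topological dimension]{Oscillating multipliers and Bochner--Riesz means for Rockland operators: weak $(1,1)$ estimates at the topological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cR$ be a positive Rockland operator, of any order, on a two-step stratified group of topological dimension $n$. We prove that a bounded function of $\cR$ is of weak type $(1,1)$ under a Besov condition of order exactly $n/2$. The groups covered include the Heisenberg and M\'etivier groups, their products, and almost every group whose first layer has more than twice the dimension of the second. Consequently, Fefferman's theorem on oscillating multipliers and Christ's theorem on Bochner--Riesz means hold on these groups with the Euclidean critical indices. We show that the indices, and the Besov condition itself, are optimal for every $\cR$.
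\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Outline}
In \cite{CR}, Cardona and Ruzhansky transferred Fefferman's weak $(1,1)$ theorem for oscillating singular integrals to graded Lie groups. They assume an oscillating H\"ormander condition on the kernel, together with a decay condition on its group Fourier transform, expressed through a Rockland operator $\cR$. The rate of decay is dictated by the homogeneous dimension $Q$. In \cite[\S1.4]{CR} they state a conjecture on oscillating functions of $\cR$, again involving $Q$, and they ask whether the topological dimension $n$ can take the place of $Q$.

We answer this question for functions of $\cR$ on a large class of two-step groups, for Rockland operators of every order. The answer comes from one endpoint multiplier theorem. It assumes no regularity of the kernel, and it also gives the weak type of Bochner--Riesz means at the critical index. We then prove that the theorem is sharp.

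\subsection{Historical aspects}
On $\R^n$, H\"ormander's theorem gives weak type $(1,1)$ for multipliers with more than $n/2$ derivatives in $L^2$, uniformly in the scale. Two well-known results lie beyond it. Fefferman \cite{Fe} treated the multipliers $e^{i|\xi|^a}(1+|\xi|)^{-an/2}$ with $0<a<1$. Christ \cite{Ch88} treated the Bochner--Riesz multiplier $(1-|\xi|^2)_+^{(n-1)/2}$. Both have exactly $n/2$ derivatives, in a suitable sense.

For sub-Laplacians on stratified groups, Christ \cite{Ch91} and Mauceri and Meda \cite{MaMe} proved H\"ormander's theorem with $Q/2$ in place of $n/2$. M\"uller and Stein \cite{MS} and Hebisch \cite{He} found that on Heisenberg groups the true threshold is $n/2$. This was extended to Rockland operators on products of M\'etivier groups \cite{HZ,Ma}, to sub-Laplacians on further two-step groups (see \cite{MM}), and recently to the Engel group \cite{HY}. For sub-Laplacians the threshold is never below $n/2$ \cite{MM,MMN}. Results adapted to a given $L^p$ space can be found in \cite{Ni,MNSS}.

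These H\"ormander type theorems need strictly more than $n/2$ derivatives. The general weak type endpoint results involve $Q$: see \cite{CW,CR} for oscillating multipliers, \cite{COSY} for Bochner--Riesz means, and \cite{SW} for imaginary powers. The work closest to ours is that of Bramati, Ciatti, Green and Wright \cite{BCGW}. They obtained endpoint estimates with the topological dimension for oscillating multipliers of the sub-Laplacian on groups of Heisenberg type. Their proof rests on M\"uller and Seeger's analysis of the wave equation on those groups \cite{MuSe}.

\subsection{The main results}
Let $G$ be a two-step stratified group with Lie algebra $\g_1\oplus\g_2$, where $[\g_1,\g_1]=\g_2\ne0$. Put $n_i=\dim\g_i$, so that $n=n_1+n_2$ and $Q=n_1+2n_2$. Given inner products on the two layers, define skew-symmetric maps $J_\mu$ on $\g_1$ by
\[
\langle J_\mu x,x'\rangle=\langle\mu,[x,x']\rangle,\qquad \mu\in\g_2 .
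\]

\begin{definition}\label{def:adm}
The group $G$ is \emph{admissible} if, for some choice of inner products, there are constants $N_0,\varepsilon_0>0$ and a Borel function $W$ from the unit ball of $\g_1$ to $[0,1]$ such that
\[
\int_{|x|\le1}\frac{dx}{W(x)}<\infty,\qquad \int_{\g_2}V(\mu)(1+|\mu|)^{\varepsilon_0}\,d\mu<\infty,
\]
where $V(\mu)=\sup_{|x|\le1}W(x)(1+|J_\mu x|)^{-N_0}$.
\end{definition}

Informally, the points $x$ at which $\mu\mapsto J_\mu x$ nearly fails to be injective must be rare. By Proposition \ref{prop:examples}, the following groups are admissible:
\begin{itemize}
\item the M\'etivier groups (those with $J_\mu$ invertible for all $\mu\ne0$), and in particular the Heisenberg and Heisenberg type groups;
\item almost every two-step group with $n_1>2n_2$;
\item direct products of these groups with each other and with $\R^k$.
\end{itemize}

In the next three theorems $G$ is admissible, $\cR$ is a positive Rockland operator on $G$ of homogeneous degree $\nu$, and $A=\cR^{1/\nu}$. We fix an integer $N>n/2$ and write $\Delta_hF(\lambda)=F(\lambda+h)-F(\lambda)$.

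\begin{theorem}\label{thm:main}
Let $F:[0,\infty)\to\mathbb C$ be a bounded Borel function with
\begin{equation}\label{eq:cond}
[F]:=\sup_{h>0}\,h^{-n/2}\Big(\int_0^\infty|\Delta_h^NF(\lambda)|^2\lambda^{n-1}\,d\lambda\Big)^{1/2}<\infty .
\end{equation}
Then $F(A)$ is of weak type $(1,1)$, and
\[
\|F(A)\|_{\wk}\le C\big(\|F\|_\infty+[F]\big).
\]
\end{theorem}

\begin{theorem}\label{thm:sharp}
\begin{enumerate}
\item[(a)] Let $a>0$, $a\ne1$ and $\beta\ge0$. The operator
\[
e^{i(1+\cR)^{a/\nu}}(1+\cR)^{-\beta/\nu}
\]
is of weak type $(1,1)$ if and only if $\beta\ge an/2$.
\item[(b)] Let $\delta\ge0$. The operator $(1-\cR)_+^\delta$ is of weak type $(1,1)$ if and only if $\delta\ge(n-1)/2$. For $\delta=(n-1)/2$ it is unbounded on $L^1$.
\item[(c)] $\|\cR^{i\tau}\|_{\wk}\sim(1+|\tau|)^{n/2}$ for $\tau\in\R$.
\end{enumerate}
\end{theorem}

The last result shows that, among conditions on the size of the coefficients in a wavelet-type expansion, the one given by Theorem \ref{thm:main} is also necessary.

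\begin{theorem}\label{thm:exact}
Let $0\ne\psi\in C_c^\infty((-1,1))$. For every finitely supported family $(c_{m,p})$, indexed by integers $m\in\mathbb Z$ and $p\ge2$,
\[
\max_{\epsilon_{m,p}=\pm1}\Big\|\sum_{m,p}\epsilon_{m,p}c_{m,p}\,\psi(2^mA-p)\Big\|_{\wk}
\sim\ \sup_m\Big(\sum_pp^{n-1}|c_{m,p}|^2\Big)^{1/2}.
\]
\end{theorem}

\begin{remark}
Condition \eqref{eq:cond} holds for every $F\in B^{n/2}_{2,\infty}(\R)$ with compact support in $(0,\infty)$. It also holds under H\"ormander's condition of any order $s\in(n/2,N)$. Indeed, the range $\lambda\sim2^k\gg h$ then contributes $O(2^{kn}(2^{-k}h)^{2s})$ to the integral. Thus Theorem \ref{thm:main} contains the weak type theorems of \cite{MS,He,HZ} for these operators. To our knowledge, Theorems \ref{thm:main}, \ref{thm:sharp}(b) and \ref{thm:exact} are new already for the sub-Laplacian on the three-dimensional Heisenberg group.
\end{remark}

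\begin{remark}
For $0<a<1$, Theorem \ref{thm:sharp}(a) concerns the operator of the conjecture in \cite{CR}. On admissible groups it lowers the order from $aQ/2$ to the optimal value $an/2$. The case $a=\nu$ is the Schr\"odinger propagator. We do not treat the general convolution kernels of \cite{CR}, which need not be functions of $\cR$.
\end{remark}

\begin{remark}[On the method]
We split the bad part of a Calder\'on--Zygmund decomposition into $L^1$ and $L^2$ pieces with geometric decay, as in \cite{Fe,Ch88,Se}. Decompositions in the central frequency go back to \cite{MS,MuSe}. Lemma \ref{lem:planch} is an endpoint form of the weighted Plancherel estimates of \cite{He,HZ,Ma}. Lemma \ref{lem:loc} uses the expansion in $e^{-\cR}$ from \cite{Hu,He}. The nondegeneracy argument in Section \ref{sec:sharp} is in the spirit of \cite{MM,MMN}.

The main new step is Lemma \ref{lem:orth}. Conjugation by a group element shifts the energy surfaces of $\cR$ by an amount proportional to the central frequency. This makes most translates of a spectral kernel almost orthogonal, and it replaces both H\"ormander's condition and the use of curvature.
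\end{remark}

\subsection{Open problems}
Our argument leaves two natural questions unanswered.

\begin{problem}
For $a=1$, is the operator in Theorem \ref{thm:sharp}(a) of weak type $(1,1)$ when $\beta=(n-1)/2$? On $\R^n$ this is a theorem of Tao \cite{Tao}.
\end{problem}

\begin{problem}
Determine all two-step groups on which Theorem \ref{thm:main} holds. In its proof, admissibility enters only through the estimate \eqref{eq:high}.
\end{problem}

\section{Fourier analysis on two-step groups}

\subsection{Two-step groups}
We identify $G$ with $\g_1\times\g_2$, with the product
\[
(x,u)(x',u')=(x+x',u+u'+\tfrac12[x,x'])
\]
and the dilations $D_r(x,u)=(rx,r^2u)$. The Carnot--Carath\'eodory norm $|g|$ is subadditive and homogeneous. It satisfies $|x|\le|g|$ and $|u|\lesssim|g|^2$. The ball $B(y,r)=\{g:|y^{-1}g|<r\}$ has measure $cr^Q$. We write $L_yf=f(y^{-1}\cdot)$ and $f*K=\int f(y)L_yK\,dy$.

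Let $f^\mu(x)=\int f(x,u)e^{-i\langle\mu,u\rangle}du$. Then
\begin{equation}\label{eq:twisted}
(f*w)^\mu(x)=\int f^\mu(z)\,w^\mu(x-z)\,e^{-\frac i2\langle J_\mu z,x\rangle}dz .
\end{equation}
For a bounded function $\omega$ on $\g_2$, define $\omega(U)$ by $(\omega(U)f)^\mu=\omega(\mu)f^\mu$. This operator commutes with left and right convolutions. A hat denotes the Euclidean Fourier transform.

\begin{proposition}\label{prop:examples}
M\'etivier groups are admissible. If $n_1>2n_2$, then Lebesgue almost every bracket $\Lambda^2\g_1\to\g_2$ defines an admissible group. The product of an admissible group with another one, or with $\R^k$, is admissible.
\end{proposition}

\begin{proof}
Put $\varsigma(x)=\min_{|\mu|=1}|J_\mu x|$. Suppose that $\varsigma^{-\gamma}$ is integrable on the unit ball for some $\gamma>n_2$. Take $W=\min(1,\varsigma)^\gamma$ and $N_0=\gamma$. Then $V(\mu)\le(1+|\mu|)^{-\gamma}$, so $G$ is admissible.

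On a M\'etivier group $\varsigma(x)\sim|x|$. Moreover $n_2<n_1$, because $\mu\mapsto J_\mu x$ is injective with values in $x^\perp$ for $x\ne0$. Any $\gamma\in(n_2,n_1)$ will do.

Next let $J_1,\dots,J_{n_2}$ be independent standard Gaussian skew-symmetric matrices. For $|x|=1$ the vectors $J_ix$ are independent standard Gaussian vectors in $x^\perp$, and
\[
\varsigma(x)\ge n_2^{-1/2}\min_i\operatorname{dist}\big(J_ix,\operatorname{span}\{J_lx:l\ne i\}\big).
\]
Each distance is the length of a standard Gaussian vector in dimension $n_1-n_2$. Hence $\mathbb E\,\varsigma(x)^{-\gamma}\lesssim|x|^{-\gamma}$ for $\gamma<n_1-n_2$. If $n_1>2n_2$ we can take $\gamma>n_2$ and apply Fubini's theorem.

For a product, multiply the functions $W$ and add the exponents $N_0$. On an abelian factor take $W=1$.
\end{proof}

\subsection{Rockland operators}
A Rockland operator is a homogeneous left-invariant differential operator that is injective on the smooth vectors of every nontrivial irreducible unitary representation. If positive, it is essentially self-adjoint and injective on $L^2(G)$; see \cite[Chapter 4]{FR}. Write $F(A)f=f*K_F$. Then
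\[
K_{F_1F_2}=K_{F_1}*K_{F_2},\qquad K_{F(\cdot/r)}=r^QK_F\circ D_r .
\]
In particular, the $L^q$ and weak type norms of $F(rA)$ do not depend on $r$. We use three standard facts.
\begin{enumerate}
\item[(R1)] The kernel $H$ of $e^{-\cR}$ is a Schwartz function, and $|H(g)|\le C\exp(-c|g|^{\nu/(\nu-1)})$ \cite{AtER}.
\item[(R2)] If $\phi\in C_c^\infty((0,\infty))$, then $K_\phi$ is a Schwartz function. There is an integer $C_2$ such that $\int(1+|g|)^2|K_\phi|\lesssim\|\phi\|_{C^{C_2}}$ whenever $\phi$ is supported in $[1/4,4]$ \cite{Hu}, \cite[\S4.5]{FR}.
\item[(R3)] Define $P$ by $\cR e^{i\langle\xi,x\rangle}=P(\xi)e^{i\langle\xi,x\rangle}$ for $\xi\in\g_1$. It is a homogeneous polynomial of degree $\nu\geq2$, and $P(\xi)\sim|\xi|^\nu$. For $\phi$ as in (R2), the Euclidean Fourier transform of $K_\phi^0$ is $\phi(P^{1/\nu})$. This is the identity $\pi(\phi(A))=\phi(\pi(\cR)^{1/\nu})$ for the characters $\pi$ of $G$ \cite{Ma11}.
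\end{enumerate}

\subsection{Plancherel and localisation estimates}

\begin{lemma}\label{lem:planch}
Let $\Phi$ be bounded and supported in $[\Lambda/2,2\Lambda]$. For $\varrho>0$,
\begin{equation}\label{eq:low}
\int_{|\mu|\le\varrho}\|K_\Phi^\mu\|_2^2\,d\mu\lesssim\varrho^{n_2}\Lambda^{n_1-1}\|\Phi\|_2^2 .
\end{equation}
If $G$ is admissible, then for $R>0$ and $M\ge0$,
\begin{equation}\label{eq:high}
\int_{R|\mu|\ge M\Lambda}\int_{|x|\le R}W(x/R)\,|K_\Phi^\mu(x)|^2\,dx\,d\mu\lesssim\frac{\Lambda^{n-1}\|\Phi\|_2^2}{(1+M)^{\varepsilon_0}R^{n_2}} .
\end{equation}
\end{lemma}

\begin{proof}
By scaling, we may assume $\Lambda=1$. Let $v,v^*\ge0$ be bounded functions with $v(r\mu)\le v^*(\mu)$ for $1/4\le r\le1$. We claim that
\begin{equation}\label{eq:v}
\int v(\mu)\|K_\Phi^\mu\|_2^2\,d\mu\lesssim\|\Phi\|_2^2\int v^*(\mu)\,d\mu .
\end{equation}
Let $\sigma$ be the spectral measure of $A$ at the vector $v^*(U)^{1/2}H$. Its mass is $O(\int v^*)$, because $\|H^\mu\|_2$ is bounded. For $1\le r\le2$, scaling and the identity $K_{\Phi(\cdot/r)}=\Phi(A/r)e^{\cR}H$ give
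\begin{align*}
\int v\,\|K_\Phi^\mu\|_2^2\,d\mu&=r^{-Q}\int v(\mu/r^2)\,\|K^\mu_{\Phi(\cdot/r)}\|_2^2\,d\mu\\
&\lesssim\int_{1/2}^4|\Phi(\lambda/r)|^2e^{2\lambda^\nu}d\sigma(\lambda).
\end{align*}
Integrating in $r$ proves \eqref{eq:v}. Taking for $v$ the indicator of a ball gives \eqref{eq:low}.

Let $X_i$ and $\tilde X_i$ be the left- and right-invariant fields associated with an orthonormal basis $(e_i)$ of $\g_1$. They commute, and
\[
((X_i-\tilde X_i)f)^\mu=i\langle J_\mu x,e_i\rangle f^\mu .
\]
By (R2), $K_\Phi=\kappa*K_\Phi*\kappa$ for a fixed Schwartz function $\kappa$. So $(X_i-\tilde X_i)^lK_\Phi$ is a finite sum of terms $\kappa'*K_\Phi*\kappa''$, with fixed $\kappa',\kappa''\in L^1$. By \eqref{eq:twisted} and Young's inequality,
\[
\int(1+|J_\mu x|)^{N_0}|K_\Phi^\mu(x)|^2\,dx\lesssim\|K_\Phi^\mu\|_2^2 .
\]
Now $W(x/R)\le V(R\mu)(1+|J_\mu x|)^{N_0}$ for $|x|\le R$. Hence \eqref{eq:high} follows from \eqref{eq:v} with $v(\mu)=V(R\mu)\mathbf 1_{R|\mu|\ge M}$ and $v^*=4^{N_0}v$.
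\end{proof}

By \eqref{eq:low}, $F(A)=0$ whenever $F=0$ almost everywhere.

\begin{lemma}\label{lem:loc}
Fix a smooth $\eta$ supported in $[1/2,2]$, and fix $\chi\in C_c^\infty(\g_2)$. There is $C_0\ge1$ with the following property. Let $t\ge1$, let $|\Phi|\le1$ on $\R$, and let $\widehat\Phi$ be supported in $[-t,t]$. Let $K$ be either $K_{\eta\Phi}$ or $\chi(rU)K_{\eta\Phi}$ with $0<r\le t^{3/2}$. Then $\|K\|_\infty\lesssim1$, and
\[
|K(g)|\lesssim|g|^{-Q-1}\qquad\text{for }|g|\ge C_0t .
\]
\end{lemma}

\begin{proof}
If $F$ is bounded and supported in $[1/2,2]$, then $K_F=\kappa*F(A)\kappa$ with $\kappa$ as above. So $\|K_F\|_\infty\le\|\kappa\|_2^2\|F\|_\infty$, which gives the first bound.

Put $S=e^{-\cR}$. By (R1) and subadditivity, $|H^{*(l+1)}(g)|\le C^{l+1}e^{-|g|}$. Summing the exponential series gives
\[
|e^{i\sigma S}H(g)|\le Ce^{C|\sigma|-|g|}.
\]
We also have $\|e^{i\sigma S}H\|_\infty\lesssim1$, since $H$ is the convolution square of the kernel of $e^{-\cR/2}$.

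Write $\eta(\lambda)e^{i\tau\lambda}=z\Psi_\tau(z)$, where $z=e^{-\lambda^\nu}$. The kernel of $\eta(A)e^{i\tau A}$ is then
\[
\frac1{2\pi}\int\widehat\Psi_\tau(\sigma)\,e^{i\sigma S}H\,d\sigma .
\]
The function $\widehat\Psi_\tau$ is uniformly bounded. By integration by parts, it is $O(|\sigma|^{-N'})$ for every $N'$ when $|\sigma|\ge C'(1+|\tau|)$. Split the integral at $|\sigma|=|g|/2C$. This shows that the kernel is $O(|g|^{-N'})$ for every $N'$ when $|g|\ge C''(1+|\tau|)$.

Choose a Schwartz function $\omega$ that does not vanish on $[1/2,2]$, with $\widehat\omega$ supported in $[-1,1]$. Then $\eta\Phi=(\eta/\omega)\,\omega\Phi$, and $\widehat{\omega\Phi}$ is bounded and supported in $[-2t,2t]$. Apply Fourier inversion to $\omega\Phi$, and the previous bound with $\eta/\omega$ in place of $\eta$. This proves the claim for $K_{\eta\Phi}$.

Finally, $\chi(rU)$ is convolution in $u$ with an $L^1$-normalised Schwartz function at scale $r$. Translations by $u'$ with $|(0,u')|\le|g|/2$ preserve the bound, once $C_0$ is doubled. The remaining $u'$ carry mass $O((r/|g|^2)^{N'})=O(|g|^{-N'/2})$.
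\end{proof}

\section{Proof of the main theorem}

We normalise $\|F\|_\infty+[F]=1$, and extend $F$ by zero to the negative axis.

\subsection{Part 1: Decomposition of the multiplier}
Choose a smooth $\eta\ge0$ supported in $[1/2,2]$ such that the functions $\eta_k=\eta(2^{-k}\cdot)$ sum to $1$ on $(0,\infty)$. Choose a Schwartz function $\varphi$ such that $\widehat\varphi$ equals $1$ on $[-1/2,1/2]$ and is supported in $[-1,1]$. Put $\varphi_m=2^m\varphi(2^m\cdot)$. Throughout this section $j$ stands for $k+m$. Define
\[
F_{k,m}=\begin{cases}\eta_k\cdot\big(F*(\varphi_m-\varphi_{m-1})\big),&j\ge1,\\ \eta_k\cdot(F*\varphi_m),&j=0,\end{cases}
\]
and let $K_{k,m}$ be the kernel of $F_{k,m}(A)$. This piece has frequency $2^k$ and spatial scale $2^m$. We claim that
\begin{equation}\label{eq:akm}
a_{k,m}^2:=2^{mn}2^{k(n-1)}\|F_{k,m}\|_2^2\qquad\text{satisfies}\qquad\sup_m\sum_{k\ge-m}a_{k,m}^2\lesssim1 .
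\end{equation}

The term with $j=0$ is clearly bounded. For the others put $h=2^{-m}$. The Fourier transform of $\varphi_m-\varphi_{m-1}$ is supported where $1/4\le|h\tau|\le1$, and there $e^{ih\tau}\ne1$. So there is a fixed Schwartz function $\tilde\varphi$ with
\[
F*(\varphi_m-\varphi_{m-1})=h^{-1}\tilde\varphi(\cdot/h)*\Delta_h^NF .
\]
Since $h+|\lambda|\le(h+|\lambda-y|)(1+|y|/h)$, Minkowski's inequality gives
\[
\sum_{k>-m}2^{k(n-1)}\|F_{k,m}\|_2^2\lesssim\int_\R|\Delta_h^NF(\lambda)|^2(h+|\lambda|)^{n-1}d\lambda\lesssim h^n .
\]
In the last step we used $[F]$ for $\lambda\ge h$ and $\|F\|_\infty$ for $-Nh\le\lambda\le h$. This proves \eqref{eq:akm}.

After rescaling by $2^k$, Lemma \ref{lem:loc} with $t=2^j$ gives $\|K_{k,m}\|_1\lesssim2^{jQ}$ and
\begin{equation}\label{eq:tail}
|K_{k,m}(g)|\lesssim2^{-k}|g|^{-Q-1}\qquad\text{for }|g|\ge C_02^m .
\end{equation}

The sums of the $F_{k,m}$ over $|k|\le k_0$ and $0\le j\le k_0$ are uniformly bounded. They converge to $F$ almost everywhere as $k_0\to\infty$, so the corresponding operators converge strongly on $L^2$. By Fatou's lemma it is enough to bound these finite sums, uniformly in $k_0$. From now on $(k,m)$ is restricted to such a finite set.

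\subsection{Part 2: The Calder\'on--Zygmund decomposition}
Let $f\in L^1\cap L^2$ and $\alpha>0$. By \cite[Chapter III]{CoW}, we can write $f=f_0+\sum_Ib_I$, where $\|f_0\|_2^2\lesssim\alpha\|f\|_1$ and the $b_I$ are supported in balls $I=B(g_I,r_I)$ of bounded overlap. Moreover
\[
\int b_I=0,\qquad\|b_I\|_1\lesssim\alpha|I|,\qquad\sum_I|I|\lesssim\|f\|_1/\alpha .
\]
The function $f_0$ is handled by $L^2$ boundedness and Chebyshev's inequality. Let $b^i$ be the sum of the $b_I$ with $2^{i-1}<r_I\le2^i$. Then $\sum_i\|b^i\|_1\lesssim\|f\|_1$, and bounded overlap gives
\begin{equation}\label{eq:spread}
\int_B|b^i|\lesssim\alpha|B|\qquad\text{for every ball $B$ of radius at least }2^i .
\end{equation}
It remains to estimate
\[
\sum_{s\in\mathbb Z}\ \sum_{k,m}b^{m-s}*K_{k,m}.
\]

\emph{The terms with $s\le0$.} Remove the union of the balls $B(g_I,(2C_0+1)r_I)$, which has measure $O(\|f\|_1/\alpha)$. By \eqref{eq:tail}, on the complement these terms have $L^1$ norm at most a constant times
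\[
\sum_i\|b^i\|_1\sum_{m\le i}\ \sum_{k\ge-m}2^{-k-i}\lesssim\|f\|_1 .
\]

\emph{The terms with $s\ge1$ and $j\le\theta s$, where $\theta=1/(2Q+2)$.} We have $K_{k,m}=\kappa_k*K_{k,m}$, where $\kappa_k=2^{kQ}\kappa\circ D_{2^k}$ and $\kappa$ is a fixed Schwartz function. The cancellation of $b_I$ gives $\|b_I*\kappa_k\|_1\lesssim2^kr_I\|b_I\|_1$. Hence
\[
\|b^{m-s}*K_{k,m}\|_1\lesssim2^{j-s}\,2^{jQ}\|b^{m-s}\|_1 .
\]
The sum over $j\le\theta s$ and over $m$ is $O(2^{-s/2}\|f\|_1)$, which is summable in $s$.

\subsection{Part 3: Non-critical central frequencies}
Fix $s\ge1$. From now on all sums are restricted to $j>\theta s$. Let $L=\lfloor\varepsilon s\rfloor$, where $0<\varepsilon\le\theta/2$ will be chosen in Part 4. Take $\chi\in C_c^\infty(\g_2)$ with $0\le\chi\le1$, equal to $1$ for $|\mu|\le1$ and to $0$ for $|\mu|\ge2$. Put $\chi_\ell=\chi(2^{m-k-\ell}U)$, and split $K_{k,m}$ into
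\[
K^{\rm lo}_{k,m}=\chi_{-L}K_{k,m},\quad K^{\rm cr}_{k,m}=(\chi_L-\chi_{-L})K_{k,m},\quad K^{\rm hi}_{k,m}=(1-\chi_L)K_{k,m}.
\]
Since $L\le j/2$, Lemma \ref{lem:loc} shows that all three kernels satisfy \eqref{eq:tail}. We claim that, for some $c>0$ and all $m$,
\begin{equation}\label{eq:L1}
\Big\|\sum_k\big(K^{\rm lo}_{k,m}+K^{\rm hi}_{k,m}\big)\Big\|_1\lesssim2^{-cs}.
\end{equation}
Once this is proved, the corresponding terms contribute $O(\|f\|_1)$ in $L^1$, after summation in $m$ and $s$.

Let $R=C_02^m$. By \eqref{eq:tail}, the integral outside $B(e,R)$ is $O(\sum_{j>\theta s}2^{-j})$. Inside this ball we use the Cauchy--Schwarz inequality. By \eqref{eq:low},
\begin{equation}\label{eq:L2piece}
\|\chi_\ell K_{k,m}\|_2^2\lesssim2^{\ell n_2}2^{-mQ}a_{k,m}^2\qquad(\ell\in\mathbb Z).
\end{equation}
The supports of the $\eta_k$ have bounded overlap. So \eqref{eq:akm} shows that $\sum_kK^{\rm lo}_{k,m}$ has norm $O(2^{-Ln_2/2})$ in $L^1(B(e,R))$.

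Next write $\sum_kK^{\rm hi}_{k,m}=\sum_{\ell>L}Z_\ell$, where $Z_\ell=\sum_k(\chi_\ell-\chi_{\ell-1})K_{k,m}$. The $k$-th term of $Z_\ell$ has central frequency
\[
2^{\ell-1}\le2^{m-k}|\mu|\le2^{\ell+1}.
\]
These shells have bounded overlap in $k$, and the weight $W(x/R)$ does not depend on $u$. So Plancherel's theorem in $u$, \eqref{eq:high} and \eqref{eq:akm} give
\begin{align*}
\int_{|x|\le R}W(x/R)|Z_\ell(g)|^2dg&\lesssim2^{-\varepsilon_0\ell}R^{-n_2}\sum_k2^{k(n-1)}\|F_{k,m}\|_2^2\\
&\lesssim2^{-\varepsilon_0\ell}R^{-Q}.
\end{align*}
The integral of $W(x/R)^{-1}$ over $B(e,R)$ is $O(R^Q)$. Therefore $\|Z_\ell\|_{L^1(B(e,R))}\lesssim2^{-\varepsilon_0\ell/2}$, and \eqref{eq:L1} follows.

\subsection{Part 4: Critical central frequencies}
We use the next lemma, which holds on every two-step group. Its proof is given in the final part.

\begin{lemma}\label{lem:orth}
Let $\Lambda,R>0$ and $t=\Lambda R$. Let $1\le M\le t$, $0<\varrho\le1/M$ and $T\ge8$. Let $K=\omega(U)K_\Phi$, where $\Phi$ and $\omega$ are bounded, $\Phi$ is supported in $[\Lambda/2,2\Lambda]$, and $\omega$ is supported where $M^{-1}\le R|\mu|/\Lambda\le2M$. Suppose that $b$ is supported in a ball of radius $R$, and that $\int_B|b|\le\alpha|B|$ for all balls $B$ of radius $\varrho R$. Then
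\[
\|b*K\|_2^2\lesssim\Big(M(T^{-1}+M\varrho)^{1/\nu}+T^{C_2}(M/t)^{1/2}\Big)\,\alpha R^Q\,\|b\|_1\|K\|_2^2 .
\]
\end{lemma}

The function $b^{m-s}*K^{\rm cr}_{k,m}$ has joint spectrum, for $A$ and the central derivatives, in the set
\[
\{(\lambda,\mu):2^{k-1}\le\lambda\le2^{k+1},\ 2^{-L}\le2^{m-k}|\mu|\le2^{L+1}\}.
\]
Each point $(\lambda,\mu)$ lies in $O(L+1)$ of these sets. Hence
\begin{equation}\label{eq:scales}
\Big\|\sum_{k,m}b^{m-s}*K^{\rm cr}_{k,m}\Big\|_2^2\lesssim(L+1)\sum_{k,m}\|b^{m-s}*K^{\rm cr}_{k,m}\|_2^2 .
\end{equation}

Fix $k$ and $m$, and write $K=K_{k,m}^{\rm cr}$. Partition $G$ into sets contained in balls of radius $2^m$ with $2^m$-separated centres. Let $b_\iota$ be the restrictions of $b^{m-s}$ to these sets. Apply Lemma \ref{lem:orth} to $b_\iota$, using \eqref{eq:spread}, with
\[
\Lambda=2^k,\quad R=2^m,\quad M=2^L,\quad\varrho=2^{-s},\quad T=8M^{\nu(n_2+2)} .
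\]
Here $t=2^j>2^{\theta s}$ and $M\le2^{\varepsilon s}$. We can therefore fix $\varepsilon$, depending only on $G$ and $\cR$, so that
\[
M\varrho\lesssim T^{-1}\qquad\text{and}\qquad T^{C_2}(M/t)^{1/2}\lesssim M^{-n_2-1}.
\]
The bracket in the lemma is then $O(M^{-n_2-1})$. By \eqref{eq:L2piece},
\[
\|b_\iota*K\|_2^2\lesssim2^{-L}a_{k,m}^2\,\alpha\|b_\iota\|_1 .
\]

Let $E=K\mathbf 1_{|g|\ge C_02^m}$. By \eqref{eq:tail} and \eqref{eq:spread}, $\|E\|_1\lesssim2^{-j}$ and $|b^{m-s}|*|E|\lesssim2^{-j}\alpha$. Hence
\[
\|b^{m-s}*E\|_2^2+\sum_\iota\|b_\iota*E\|_2^2\lesssim2^{-2j}\alpha\|b^{m-s}\|_1 .
\]
The supports of the functions $b_\iota*(K-E)$ have bounded overlap. Combining these facts, we obtain
\[
\|b^{m-s}*K\|_2^2\lesssim(2^{-L}a_{k,m}^2+2^{-2j})\,\alpha\|b^{m-s}\|_1 .
\]
By \eqref{eq:akm}, the right side of \eqref{eq:scales} is therefore at most
\[
C(L+1)(2^{-L}+2^{-2\theta s})\,\alpha\|f\|_1 .
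\]
The square roots of these bounds are summable in $s$. So the sum of all the critical terms has squared $L^2$ norm $O(\alpha\|f\|_1)$. Chebyshev's inequality now proves Theorem \ref{thm:main}, given Lemma \ref{lem:orth}.

\subsection{Final Part: Almost orthogonality of translates}
We first compare twisted and ordinary convolution. For $q\in L^1(\g_1)$ and $\mu\neq0$ let
\[
\mathcal Tw(x)=\int q(z)w(x-z)e^{-\frac i2\langle J_\mu z,x\rangle}dz .
\]
We claim that
\begin{equation}\label{eq:compare}
\|\mathcal T\|_{L^2\to L^2}\le\|\widehat q\,\|_\infty+C|\mu|^{1/2}\int|z||q(z)|\,dz .
\end{equation}
Take a real $\zeta\in C_c^\infty(\g_1)$ with $\|\zeta\|_2=1$, and put $\zeta_a(x)=r^{-n_1/2}\zeta((x-a)/r)$. Let $\mathcal T_a$ be ordinary convolution with $q(z)e^{-\frac i2\langle J_\mu z,a\rangle}$. Its norm is $\|\widehat q\,\|_\infty$. Since $\int\zeta_a(x)^2da=1$, the operator $\int\zeta_a\mathcal T_a\zeta_a\,da$ has norm at most $\|\widehat q\,\|_\infty$. Its kernel at $(x,x-z)$ differs from that of $\mathcal T$ by at most
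\[
C|q(z)|\,(|z|/r+|\mu||z|r).
\]
Take $r=|\mu|^{-1/2}$ and apply Schur's test. This proves \eqref{eq:compare}.

\begin{proof}[Proof of Lemma \ref{lem:orth}]
By dilation and left translation, we may assume that $\Lambda=1$, $R=t$, and $b$ is supported in $B(e,t)$. Fubini's theorem and the hypothesis on $b$ give, for measurable $Y\subset G$,
\begin{equation}\label{eq:nbhd}
\int_Y|b|\le\alpha\,|Y'|,\qquad\text{where }Y'=\bigcup_{y\in Y}B(y,\varrho t).
\end{equation}
In particular $\|b\|_1\lesssim\alpha t^Q$.

Cut $[1/2,2]$ into intervals of length at most $1/T$, and split $\Phi$ accordingly. The resulting pieces of $K$ are mutually orthogonal, and so are those of $b*K$. We may thus assume that $\Phi$ is supported in $[\lambda_0-1/T,\lambda_0+1/T]$ for some $\lambda_0\in[1/2,2]$.

Let $\phi(\lambda)=\phi_0(T(\lambda-\lambda_0))$, where $\phi_0\in C_c^\infty((-2,2))$ satisfies $0\le\phi_0\le1$ and equals $1$ on $[-1,1]$. The operator $Sf=K_\phi*f$ is self-adjoint, and $SK=K$. Put $S_y=L_ySL_y^{-1}$, so that $S_yL_yK=L_yK$. For $w=b*K$ we then have
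\[
\|w\|_2^2=\int b(y)\langle L_yK,S_yw\rangle\,dy .
\]
By the Cauchy--Schwarz inequality,
\[
\|w\|_2^4\le\|K\|_2^2\,\|b\|_1\int|b(y)|\,\|S_yw\|_2^2\,dy=\|K\|_2^2\,\|b\|_1\,\langle q*w,w\rangle ,
\]
where
\[
q(g)=\int|b(y)|\,\kappa(y^{-1}gy)\,dy,\qquad\kappa=K_{\phi^2}.
\]
It is therefore enough to bound twisted convolution with $q^\mu$ by the bracket in the lemma times $C\alpha t^Q$, for $M^{-1}\le t|\mu|\le2M$.

If $y=(y_1,y_2)$, then $y^{-1}(x,u)y=(x,u-[y_1,x])$. Consequently
\[
q^\mu(x)=\kappa^\mu(x)\int|b(y)|e^{-i\langle J_\mu y_1,x\rangle}dy ,
\]
and
\[
\widehat{q^\mu}(\xi)=\int|b(y)|\,\widehat{\kappa^\mu}(\xi+J_\mu y_1)\,dy .
\]
By (R2), $\int|x||q^\mu(x)|\,dx\lesssim T^{C_2}\|b\|_1$ and $\|\kappa^\mu-\kappa^0\|_1\lesssim|\mu|T^{C_2}$. By (R3), $\widehat{\kappa^0}=\phi^2(P^{1/\nu})$. Since $|\mu|\le2M/t\le2$, inequality \eqref{eq:compare} bounds the norm of the twisted convolution by
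\[
\sup_\xi\int_{Y_\xi}|b|+CT^{C_2}(M/t)^{1/2}\alpha t^Q,
\]
where
\[
Y_\xi=\{y\in B(e,t):|P(\xi+J_\mu y_1)-\lambda_0^\nu|\le C/T\}.
\]

On $Y_\xi$ we have $|\xi+J_\mu y_1|\lesssim1$. Moving $y$ by at most $\varrho t$ changes $J_\mu y_1$ by $O(M\varrho)$. Therefore $Y_\xi'\subset B(e,2t)$, and on $Y'_\xi$
\[
|P(\xi+J_\mu y_1)-\lambda_0^\nu|\lesssim\delta:=T^{-1}+M\varrho .
\]
Since $[\g_1,\g_1]=\g_2$, there is a unit vector $v\in\g_1$ with $|J_\mu v|\gtrsim|\mu|$. On each line parallel to $v$, the function $y_1\mapsto P(\xi+J_\mu y_1)-\lambda_0^\nu$ is a polynomial of degree $\nu$ with leading coefficient $P(J_\mu v)\gtrsim|\mu|^\nu$. Factoring this polynomial, we see that it is $O(\delta)$ only on a set of length
\[
O(\delta^{1/\nu}/|\mu|)=O(\delta^{1/\nu}Mt).
\]
Hence $|Y_\xi'|\lesssim M\delta^{1/\nu}t^Q$. Together with \eqref{eq:nbhd}, this proves the lemma and completes the proof of Theorem \ref{thm:main}.
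\end{proof}

\section{Proof of the sharp results}\label{sec:sharp}

\subsection{The upper bounds}
In each case below, the range $0\le\lambda\le h$ contributes $O(h^n\|F\|_\infty^2)$ to the integral in \eqref{eq:cond}.

For Theorem \ref{thm:sharp}(a), let $F(\lambda)=e^{i(1+\lambda^\nu)^{a/\nu}}(1+\lambda^\nu)^{-\beta/\nu}$ with $\beta\ge an/2$. For $\lambda\ge h$,
\[
|\Delta_h^NF(\lambda)|\lesssim(1+\lambda)^{-an/2}\min\{1,h\lambda^{-1}(1+\lambda)^a\}^N .
\]
The range $h\le\lambda\le1$ contributes $O(h^n)$. On the remaining range substitute $r=\lambda^{1-a}$. This gives at most
\[
C|1-a|^{-1}\int_0^\infty r^{n-1}\min(1,h/r)^{2N}dr\lesssim h^n .
\]

For (b), let $F(\lambda)=(1-\lambda^\nu)_+^\delta$ with $\delta\ge(n-1)/2$. Then $\Delta_h^NF$ vanishes for $\lambda>1$, so the case $h\ge1$ is trivial. For $h<1$ use
\[
|\Delta_h^NF(\lambda)|\lesssim h^N(h+|1-\lambda|)^{(n-1)/2-N}.
\]

For (c), use $|\Delta_h^N\lambda^{i\nu\tau}|\lesssim\min\{1,(1+|\tau|)h/\lambda\}^N$. It gives $[F]\lesssim(1+|\tau|)^{n/2}$.

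For Theorem \ref{thm:exact}, suppose that the right side equals $1$, and let $F_m=\sum_p\epsilon_{m,p}c_{m,p}\psi(2^m\cdot-p)$. Then
\[
|F_m(\lambda)|\lesssim(2^m\lambda)^{-(n-1)/2}\mathbf 1_{2^m\lambda\ge1}
\]
and
\[
\int_0^\infty|\Delta_h^NF_m|^2\lambda^{n-1}d\lambda\lesssim2^{-mn}\min(1,2^mh)^{2N}.
\]
Summing over $m$ shows that $F=\sum_mF_m$ satisfies $\|F\|_\infty+[F]\lesssim1$.

In all four cases, Theorem \ref{thm:main} gives the required upper bound.

\subsection{An asymptotic formula}
From now on $h>0$ is a small parameter, and $G$ is identified with $\R^n$.

\begin{lemma}\label{lem:wkb}
Let $\sigma\ne0$ and $T_0>|\sigma|$. There exist a Schwartz function $f$, an open interval $\mathcal I\ni1$, a bounded neighbourhood $O$ of a point $g_0$, smooth real functions $\rho,\vartheta$ on $O$ with $\rho(g_0)=\sigma$, and a smooth nowhere vanishing function $\mathfrak b$ on $\mathcal I\times O$, with the following property.

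Let $F=F_h$ be uniformly bounded smooth functions supported in $\mathcal I$, with
\begin{equation}\label{eq:band}
\int_{|t|\ge T_0}\Big|\int F(\lambda)e^{it\lambda^\nu/h}\lambda^{\nu-1}d\lambda\Big|\,dt=O(h^\infty).
\end{equation}
Put $f_h(x,u)=h^{-n}f(x/h,u/h)$. Then, up to an error $O(h^\infty)$ in $L^2(O)$,
\begin{equation}\label{eq:asym}
F(hA)f_h(g)=\frac{e^{i\vartheta(g)/h}}{h^{(n+1)/2}}\int F(\lambda)e^{i\lambda\rho(g)/h}\big(\mathfrak b(\lambda,g)+O(h)\big)\,d\lambda .
\end{equation}
\end{lemma}

\begin{proof}
The operator $P_h=h^\nu\cR$ is a semiclassical differential operator with polynomial coefficients. Its principal symbol is
\[
\mathfrak p(g,\Xi)=P(\zeta),\qquad\text{where }\Xi=(\xi,\mu)\text{ and }\zeta=\xi+\tfrac12J_\mu x .
\]
Along its Hamiltonian flow $\mu$ is constant, and
\[
\dot x=\nabla P(\zeta),\qquad\dot u=\tfrac12[x,\dot x],\qquad\dot\zeta=J_\mu\nabla P(\zeta).
\]
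We consider trajectories $(g(t),\Xi(t))$ with $g(0)=e$.

\emph{Step 1: A nondegenerate trajectory.} Take a point of $\{P=1\}$ farthest from the origin. There $P$ touches a multiple of $|\xi|^\nu$ from above, so the Hessian $P''$ is positive definite. In particular $\nabla P$ is an open map near this point.

If $W(x)>0$, then $\mu\mapsto J_\mu x$ is injective. Otherwise $V$ would be bounded below on an infinite tube, contradicting its integrability. So injectivity holds for almost every $x$. By perturbation and homogeneity we find $\xi_0$ such that $P(\xi_0)=1$, $P''(\xi_0)>0$, and $\mu\mapsto J_\mu v$ is injective for $v=\nabla P(\xi_0)$. Put
\[
\Xi_0=(\xi_0,0),\qquad t_0=\sigma/\nu,\qquad g_0=(t_0v,0).
\]

For $\mu=0$ the trajectories are $\Xi(t)=(\xi,0)$ and $g(t)=(t\nabla P(\xi),0)$. The map $(t,\xi)\mapsto(P(\xi),t\nabla P(\xi))$ has invertible derivative at $(t_0,\xi_0)$. Indeed, if $(\delta t,\delta\xi)$ is in its kernel, then $\langle v,\delta\xi\rangle=0$ and $\delta t\,v+t_0P''\delta\xi=0$. So $\langle P''\delta\xi,\delta\xi\rangle=0$, and both $\delta\xi$ and $\delta t$ vanish.

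Now linearise the flow at $\Xi_0$ in the direction $(0,\mu')$. This gives
\[
\delta x(t)=\tfrac{t^2}2P''J_{\mu'}v,\qquad\delta u(t)=\tfrac{t^3}{12}[v,P''J_{\mu'}v].
\]
Hence $\langle\mu',\delta u(t_0)\rangle=\tfrac{t_0^3}{12}\langle J_{\mu'}v,P''J_{\mu'}v\rangle\ne0$ for $\mu'\neq0$. Since $u=0$ whenever $\mu=0$, we conclude that
\begin{equation}\label{eq:diffeo}
(t,\Xi(0))\longmapsto(\mathfrak p,g(t))\quad\text{is a local diffeomorphism at }(t_0,\Xi_0).
\end{equation}

\emph{Step 2: The parametrix.} The derivative of $\Xi(0)\mapsto\Xi(t)$ at $\Xi_0$ is unipotent. So this map is a diffeomorphism on a small ball $\Omega$ around $\Xi_0$, for all $|t|\le2T_0$. Take $\mathfrak a\in C_c^\infty(\Omega)$ with $\mathfrak a(\Xi_0)=1$, and let $f$ be its inverse Fourier transform.

The semiclassical Fourier transform turns $P_h$ into a differential operator in $\Xi$, and $f_h$ into $\mathfrak a$. The ordinary WKB method \cite[Chapter 10]{Zw} therefore applies, with no caustics. Together with Duhamel's formula it gives, for $|t|\le2T_0$ and up to $O(h^\infty)$ in $L^2$,
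\[
e^{-itP_h/h}f_h(g)=(2\pi h)^{-n}\int e^{i(\langle g,\Xi\rangle+\varphi(t,\Xi))/h}\,\mathfrak a(t,\Xi;h)\,d\Xi .
\]
Here $\partial_t\varphi+\mathfrak p(-\partial_\Xi\varphi,\Xi)=0$, $\varphi(0,\cdot)=0$, and $-\partial_\Xi\varphi(t,\Xi(t))=g(t)$. The amplitude has an expansion in powers of $h$, and its support is transported by the flow. Its leading term does not vanish at $(t_0,\Xi_0)$.

\emph{Step 3: Stationary phase.} By Fourier inversion,
\[
F(hA)=\frac\nu{2\pi h}\int\!\!\int F(\lambda)\lambda^{\nu-1}e^{it\lambda^\nu/h}\,d\lambda\ e^{-itP_h/h}\,dt .
\]
By \eqref{eq:band}, we may insert a cutoff in $t$ that equals $1$ on $[-T_0,T_0]$ and is supported in $[-2T_0,2T_0]$. For fixed $(\lambda,g)$ we obtain an integral in $(t,\Xi)$ with phase
\[
t\lambda^\nu+\langle g,\Xi\rangle+\varphi(t,\Xi).
\]
The gradient of this phase is $(\lambda^\nu-\mathfrak p,\ g-g(t))$. Suppose that $\Omega$ is small and $(\lambda,g)$ is near $(1,g_0)$. Then every critical point is near $(t_0,\Xi_0)$, because $tv=t_0v$ forces $t=t_0$. By \eqref{eq:diffeo}, there is exactly one critical point, and it is nondegenerate. Stationary phase in $n+1$ variables now gives \eqref{eq:asym}, with the critical value $\Upsilon(\lambda,g)$ in place of $\lambda\rho(g)+\vartheta(g)$.

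Let $t(\lambda,g)$ be the critical time. Since $\mathfrak p$ is homogeneous of degree $\nu$ in $\Xi$, we have $t(\lambda,g)=\lambda^{1-\nu}t(1,g)$. Thus
\[
\partial_\lambda\Upsilon=\nu\lambda^{\nu-1}t(\lambda,g)=\nu t(1,g)=:\rho(g)
\]
does not depend on $\lambda$, and $\rho(g_0)=\nu t_0=\sigma$.
\end{proof}

We apply the lemma after multiplying by a smooth cutoff $\eta_*$ that is supported in $\mathcal I\cap[1/2,2]$ and equals $1$ near $1$. This increases the norms we consider by at most a constant factor, because $\eta_*(A)$ is bounded on every $L^q$. Note also that $\|f_h\|_q\sim h^{-n/q'}$.

\subsection{The lower bounds in Theorem \ref{thm:sharp}}
Suppose that $F_h=q_he^{i\Theta_h/h}$ on $[1/2,2]$, where $q_h\to q$ and $\Theta_h\to\Theta$ in $C^\infty$, the phases are real, and $q(1)\Theta'(1)\Theta''(1)\ne0$. Integration by parts gives \eqref{eq:band} for $\eta_*F_h$, with $T_0$ depending only on $\Theta$. Take $\sigma=-\Theta'(1)$, and let $\eta_*$ have small support. By stationary phase in $\lambda$, the right side of \eqref{eq:asym} has modulus at least $ch^{-n/2}$ on a fixed neighbourhood of $g_0$. Hence
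\[
\|F_h(A)\|_{\wk}\gtrsim h^{-n/2}.
\]

For (a), apply this to $R^\beta F(R\lambda)$ with $h=R^{-a}$ and $\Theta=\lambda^a$. Weak type $(1,1)$ then forces $R^\beta\gtrsim R^{an/2}$ as $R\to\infty$, so $\beta\ge an/2$.

For (c) with $|\tau|$ large, take $h=1/|\tau|$ and $\Theta=\pm\nu\log\lambda$. For bounded $\tau$, let $K$ be the kernel of $\eta_*(A)\cR^{i\tau}$. Testing on an approximate identity bounds the norm of this operator from below by
\[
\|K\|_{L^{1,\infty}}\gtrsim\|K\|_2^2/\|K\|_\infty\gtrsim1 .
\]

For (b), let $\Psi$ be nonzero with $\widehat\Psi\in C_c^\infty(\R\setminus\{0\})$. The function $\eta_*(\lambda)\Psi(h^{-1}\log\lambda)$ is a superposition of the functions $\eta_*(\lambda)e^{iy\log\lambda/h}$ with $y$ bounded. So it satisfies \eqref{eq:band}. Substituting $\lambda=e^{hy}$, we find that the integral in \eqref{eq:asym} equals
\[
he^{i\rho(g)/h}\big(\mathfrak b(1,g)\widehat\Psi(-\rho(g))+o(1)\big).
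\]
Choose $\sigma$ with $\widehat\Psi(-\sigma)\ne0$. Then, for $1\le q\le2$,
\begin{equation}\label{eq:bump}
\|\Psi(h^{-1}\log A)\|_{L^q\to L^q}\gtrsim h^{-(n-1)/2+n/q'} .
\end{equation}

We transfer this to other multipliers by averaging over dilations. Given bounded functions $F_h$, put $\tilde F_h(y)=F_h(e^{hy})$. Suppose that, on some open interval not containing $0$, the Fourier transforms of $h^{-\delta}\tilde F_h$ converge in $C^\infty$ to a nowhere vanishing function. Take $\widehat\Psi$ supported in that interval, and define $w_h$ by $\widehat w_h=h^\delta\widehat\Psi/\widehat{\tilde F_h}$. The functions $w_h$ are bounded in the Schwartz space and have integral zero. Moreover
\begin{equation}\label{eq:average}
h^\delta\,\Psi(h^{-1}\log\lambda)=\int F_h(e^{-hy}\lambda)\,w_h(y)\,dy .
\end{equation}
By dilation invariance and \eqref{eq:bump},
\begin{equation}\label{eq:lower}
\|F_h(A)\|_{L^q\to L^q}\gtrsim h^{\delta-(n-1)/2+n/q'} .
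\end{equation}

Now let $F_h=F=(1-\lambda^\nu)_+^\delta$. At a point $\tau>0$, the Fourier transform of $\tilde F_h$ is
\[
\frac{\Gamma(\delta+1)\,\Gamma(z)}{\nu h\,\Gamma(z+\delta+1)},\qquad z=\frac{-i\tau}{\nu h}.
\]
By Stirling's formula this is asymptotic to $(\nu h)^\delta\Gamma(\delta+1)(-i\tau)^{-\delta-1}$, uniformly on a complex neighbourhood of $\tau$. So \eqref{eq:lower} applies.

If $F(A)$ is of weak type $(1,1)$, then by interpolation it is bounded on $L^q$ for $1<q<2$. Letting $h\to0$ and then $q\to1$ gives $\delta\ge(n-1)/2$.

Finally let $\delta=(n-1)/2$, and suppose that $F(A)$ is bounded on $L^1$. Its kernel is then a finite measure and lies in $L^2$, so it lies in $L^1$. Dilations act continuously on $L^1$, and $\int w_h=0$. So the kernel of the right side of \eqref{eq:average} tends to $0$ in $L^1$. This contradicts \eqref{eq:bump} with $q=1$. Theorem \ref{thm:sharp} is proved.\qed

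\subsection{The lower bound in Theorem \ref{thm:exact}}
Let $K_p$ be the kernel of $\psi(A-p)$. We first show that there are a ball $B$, a constant $c>0$ and sets $E_p\subset B$ such that
\begin{equation}\label{eq:Ep}
|E_p|\ge c,\qquad|K_p|\ge c\,p^{(n-1)/2}\ \text{ on }E_p .
\end{equation}
Since $K_p\ne0$, it is enough to consider large $p$.

Put $h=1/p$ and $F_h(\lambda)=\psi((\lambda-1)/h)$. Then $\tilde F_h\to\psi$ in $C_c^\infty$. So \eqref{eq:lower}, with $\delta=0$ and $q=1$, gives
\[
\|K_p\|_1\gtrsim p^{(n-1)/2}.
\]
On the other hand, if $\Phi$ is supported in $[p/2,2p]$ and $E\subset B(e,R)$, then \eqref{eq:high} with $M=0$ gives
\begin{equation}\label{eq:ui}
\int_E|K_\Phi|\lesssim\Big(\int_E\frac{dg}{W(x/R)}\Big)^{1/2}R^{-n_2/2}\,p^{(n-1)/2}\|\Phi\|_2 .
\end{equation}

For large $R$, write $\psi=\psi_1+\psi_2$, where $\psi_1$ is uniformly bounded, $\widehat\psi_1$ is supported in $[-R/C_0,R/C_0]$, and $\|\psi_2\|_2\lesssim R^{-n}$. We estimate $K_p$ on the annulus $R\le|g|<2R$. Apply Lemma \ref{lem:loc}, rescaled by $p$, to $\eta_*(\lambda/p)\psi_1(\lambda-p)$, and apply \eqref{eq:ui} to $\eta_*(\lambda/p)\psi_2(\lambda-p)$. This shows that the integral of $|K_p|$ over the annulus is $O(R^{-1}p^{(n-1)/2})$. Hence there is a fixed ball $B$ with
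\[
\int_B|K_p|\gtrsim p^{(n-1)/2}.
\]
By \eqref{eq:ui}, the functions $p^{-(n-1)/2}K_p$ are uniformly integrable on $B$. These two facts imply \eqref{eq:Ep}.

Now fix $m$. The part of the sum with this $m$ is the mean of two signed sums, whose signs are opposite at all other scales. By the quasi-triangle inequality and dilation invariance, we may therefore assume that only $m=0$ occurs. Put
\[
\Sigma^2=\sum_pp^{n-1}|c_{0,p}|^2 .
\]
The function $\sum_pp^{n-1}|c_{0,p}|^2\mathbf 1_{E_p}$ is supported in $B$, is at most $\Sigma^2$, and has integral at least $c\Sigma^2$. Hence $\sum_p|c_{0,p}K_p|^2\gtrsim\Sigma^2$ on a set whose measure is bounded below.

By the Paley--Zygmund inequality for Rademacher sums and Fubini's theorem, there is a choice of signs for which $K=\sum_p\epsilon_{0,p}c_{0,p}K_p$ satisfies $\|K\|_{L^{1,\infty}}\gtrsim\Sigma$. Testing on an approximate identity shows that the weak type norm of $f\mapsto f*K$ is at least $\|K\|_{L^{1,\infty}}$. This proves Theorem \ref{thm:exact}.\qed

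\begin{thebibliography}{99}

\bibitem{AtER} P. Auscher, A. F. M. ter Elst and D. W. Robinson, \emph{On positive Rockland operators}, Colloq. Math. 67 (1994).

\bibitem{BCGW} R. Bramati, P. Ciatti, J. Green and J. Wright, \emph{Oscillating spectral multipliers on groups of Heisenberg type}, Rev. Mat. Iberoam. 38 (2022).

\bibitem{CR} D. Cardona and M. Ruzhansky, \emph{Oscillating singular integral operators on graded Lie groups revisited}, arXiv preprint (2022).

\bibitem{COSY} P. Chen, E. M. Ouhabaz, A. Sikora and L. Yan, \emph{Restriction estimates, sharp spectral multipliers and endpoint estimates for Bochner--Riesz means}, J. Anal. Math. 129 (2016).

\bibitem{Ch88} M. Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. 128 (1988).

\bibitem{Ch91} M. Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. 328 (1991).

\bibitem{CW} P. Ciatti and J. Wright, \emph{Strongly singular integrals on stratified groups}, in Geometric Aspects of Harmonic Analysis, Springer, 2021.

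\bibitem{CoW} R. R. Coifman and G. Weiss, \emph{Analyse harmonique non-commutative sur certains espaces homog\`enes}, Lecture Notes in Math. 242, Springer, 1971.

\bibitem{Fe} C. Fefferman, \emph{Inequalities for strongly singular convolution operators}, Acta Math. 124 (1970).

\bibitem{FR} V. Fischer and M. Ruzhansky, \emph{Quantization on Nilpotent Lie Groups}, Progr. Math. 314, Birkh\"auser, 2016.

\bibitem{HY} Z. Han and Z. Yang, \emph{A sharp spectral multiplier theorem on the Engel group}, arXiv:2610.08976.

\bibitem{He} W. Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. 65 (1993).

\bibitem{HZ} W. Hebisch and J. Zienkiewicz, \emph{Multiplier theorem on generalized Heisenberg groups II}, Colloq. Math. 69 (1995).

\bibitem{Hu} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. 78 (1984).

\bibitem{Ma11} A. Martini, \emph{Spectral theory for commutative algebras of differential operators on Lie groups}, J. Funct. Anal. 260 (2011).

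\bibitem{Ma} A. Martini, \emph{Analysis of joint spectral multipliers on Lie groups of polynomial growth}, Ann. Inst. Fourier 62 (2012).

\bibitem{MM} A. Martini and D. M\"uller, \emph{Spectral multipliers on 2-step groups: topological versus homogeneous dimension}, Geom. Funct. Anal. 26 (2016).

\bibitem{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. 25 (2023).

\bibitem{MaMe} G. Mauceri and S. Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoam. 6 (1990).

\bibitem{MNSS} D. M\"uller, L. Niedorf, A. Seeger and B. Stovall, \emph{Bochner--Riesz means on the Heisenberg group}, arXiv:2607.02189.

\bibitem{MuSe} D. M\"uller and A. Seeger, \emph{Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type}, Anal. PDE 8 (2015).

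\bibitem{MS} D. M\"uller and E. M. Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. 73 (1994).

\bibitem{Ni} L. Niedorf, \emph{An $L^p$-spectral multiplier theorem with sharp $p$-specific regularity bound on Heisenberg type groups}, arXiv:2203.01307.

\bibitem{Se} A. Seeger, \emph{Singular integral operators with rough convolution kernels}, J. Amer. Math. Soc. 9 (1996).

\bibitem{SW} A. Sikora and J. Wright, \emph{Imaginary powers of Laplace operators}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem{Tao} T. Tao, \emph{The weak-type $(1,1)$ of Fourier integral operators of order $-(n-1)/2$}, J. Aust. Math. Soc. 76 (2004).

\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
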